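\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true]{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\M}{\mathcal M}
\newcommand{\cA}{\mathcal A}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\eps}{\varepsilon}
\newcommand{\den}{\operatorname{den}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\one}{\mathbf 1}

\title[Spherical maximal functions with arbitrary radii]{Endpoint estimates for spherical maximal functions with arbitrary sets of radii}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In all sufficiently high dimensions, and for every $p>1$, we characterize by covering numbers the sets $E\subset(0,\infty)$ for which the spherical maximal operator with radii in $E$ is of weak type $(p,p)$. For $E\subset[1,2]$ the same condition characterizes strong type. This confirms, in those dimensions, the endpoint conjectures arising from the work of Seeger, Wainger and Wright. In every dimension $d\ge2$ we obtain the same results for $p$ close to $1$. The proof rests on a packing estimate for families of spheres, which is a form of the Besicovitch projection theorem with polynomial bounds.
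\end{abstract}
\maketitle

\section{Introduction}

For $d\ge2$ let $A_tf(x)$ be the mean of $f\in C_c(\R^d)$ over the sphere with center $x$ and radius $t$. Given $E\subset(0,\infty)$, set
\[
 \M_Ef(x)=\sup_{t\in E}|A_tf(x)|.
\]
By the theorems of Stein \cite{Stein} and Bourgain \cite{Bourgain}, $\M_E$ is bounded on $L^p$ for every $E$ when $p>d/(d-1)$. For $E=[1,2]$ all strong type $L^p\to L^q$ bounds are now known, the last endpoint having been obtained by Lee--Zhao \cite{LZ}.

For $p\le d/(d-1)$ the answer depends on the size of $E$. Let $N(E,\delta)$ be the least number of intervals of length $\delta$ that cover $E$, and write
\[
 E^k=E\cap[2^k,2^{k+1}),\qquad N_{k,n}=N(E^k,2^{k-n}),\qquad k\in\Z,\ n\ge0.
\]
Seeger--Wainger--Wright \cite{SWW95} determined the critical exponent of $\M_E$ from these numbers. In \cite{SWW97} they settled the behavior at the critical exponent on radial functions. For $1<p<d/(d-1)$ and $p\le q\le\infty$, the operator $\M_E$ maps radial $L^p$ functions to $L^{p,q}$ if and only if
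\begin{equation}\label{eq:Cpq}
 \sup_{j\in\Z}\big\|\{2^{-n(d-1)/p'}N_{j+n,n}^{1/p}\}_{n\ge0}\big\|_{\ell^q}<\infty.
\end{equation}
For $p=d/(d-1)$ and $d\ge3$, the condition for weak type on radial functions is
\begin{equation}\label{eq:Clog}
 \sup_{k,n}\,(n+2)^{1/(d-1)}2^{-n}N_{k,n}<\infty.
\end{equation}
It is conjectured that the same conditions characterize weak type on all of $L^p$, and strong type when $E\subset[1,2]$; see Roos--Seeger \cite[Section~3]{RS}.

Our main result proves these conjectures in high dimensions.

\begin{theorem}\label{thm:main}
There is an absolute constant $p_0\in(1,3/2)$ such that the following holds for all $d\ge2$, $1<p<p_0$, and $E\subset(0,\infty)$.
\begin{enumerate}
\item[(i)] Let $p<d/(d-1)$ and $p\le q\le\infty$. Then $\M_E$ maps $L^p(\R^d)$ to $L^{p,q}(\R^d)$ if and only if \eqref{eq:Cpq} holds.
\item[(ii)] Let $p=d/(d-1)$. Then $\M_E$ is of weak type $(p,p)$ if and only if \eqref{eq:Clog} holds. For $E\subset[1,2]$ this is also equivalent to strong type $(p,p)$.
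\end{enumerate}
\end{theorem}

Since $p_0$ does not depend on $d$, the theorem covers the whole range $1<p\le d/(d-1)$ as soon as $d>p_0'$. By Stein's maximal principle, applied as in \cite[Corollary~1.3]{STW}, we obtain the following answer to the question of pointwise convergence.

\begin{corollary}
Let $d>p_0'$, $1<p<\infty$, and $E=\{t_j\}$ with $t_j\to0$. Then $A_{t_j}f\to f$ almost everywhere for all $f\in L^p(\R^d)$ if and only if one of the following holds: $p<d/(d-1)$ and $\sup_{k,n}2^{-n(d-1)(p-1)}N_{k,n}<\infty$; $p=d/(d-1)$ and \eqref{eq:Clog} holds; or $p>d/(d-1)$.
\end{corollary}

The constant $p_0$ given by the proof is very close to $1$, and we have not computed it. In low dimensions we obtain nothing for $p_0\le p\le d/(d-1)$.

\subsubsection*{A packing estimate for spheres}
The following example shows what a proof has to accomplish; compare \cite[Section~8.2]{STW}. Let $E\subset[1,2]$ be a Cantor set of dimension $\beta=(d-1)(p-1)$, and let $Y\subset\R^d$ be a Cantor set of dimension $1-\beta$, with $2^{-j}$-neighborhoods $Y_j$. The function $f=\sum_{j=1}^J2^{j(d-1)}\one_{Y_j}$ has $\|f\|_p^p\simeq J$. On the other hand $\M_Ef\gtrsim J$ on the $2^{-J-1}$-neighborhood of the union of the spheres with center in $Y$ and radius in $E$. A weak type estimate therefore forces this neighborhood to have measure $O(J^{1-p})$. This is a power law for a curved version of the Favard length of the one-dimensional set $Y\times E$. We prove a general estimate of this kind.

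\begin{theorem}\label{thm:packing}
There is an absolute constant $K_1$ such that the following holds for $d\ge2$ and $0<\kappa<\kappa(d)$. Let $U\subset\R^d$ have finite measure, let $z=(y,t):U\to\R^d\times[1,2]$ be measurable with $|x-y(x)|=t(x)$, and let $\mu$ be the image of Lebesgue measure on $U$ under $z$. Let $\cS$ be a finite family of dyadic cubes in $\R^{d+1}$ of side at most $1$. Suppose that for each $Q\in\cS$,
\begin{enumerate}
\item[(a)] $\mu(Q)\ge\kappa\,\ell(Q)$;
\item[(b)] on each coordinate axis, the distinct projections of the cubes of $\cS$ strictly contained in $Q$ have total length at most $\kappa^{50}\ell(Q)$.
\end{enumerate}
Then $\sum_{Q\in\cS}\mu(Q)\le\kappa^{-K_1}|U|$.
\end{theorem}

\subsubsection*{Related work}
The closest earlier result is due to Seeger--Tao--Wright \cite{STW}. They proved Theorem~\ref{thm:main}(i) for $q=p$ and $q=\infty$, in all dimensions and for all $1<p<d/(d-1)$, under a regularity hypothesis. This hypothesis asks that each $E^k$ be covered by relatively few nearly equally spaced sets, and it fails for Cantor sets. For general sets they obtained restricted weak type. At $p=d/(d-1)$ their weak type result also requires an extra iterated logarithm in \eqref{eq:Clog}. Recent endpoint results with power weights \cite{FLLRS} concern convex sequences.

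Power laws for Favard length were obtained by Nazarov--Peres--Volberg \cite{NPV} for the four-corner Cantor set; see \cite{BLV} for rational product sets. These arguments use self-similarity and arithmetic. Quantitative versions of the projection theorem of Besicovitch \cite{Bes} for general sets, with much weaker bounds, are due to Tao \cite{Tao} and D\k abrowski \cite{Dab}. Two ideas in Section~\ref{sec:move} come from this circle of work. That crossings confined to a small set of directions force a high density goes back to \cite{Bes}. Passing between sets of good directions in steps of size $1+\eps$ is in the spirit of \cite{Dab}. The last step of Section~\ref{sec:packing} is a quantitative two-projection argument, as in \cite{Tao}. Lemma~\ref{lem:between}(i) is an observation familiar from monotonicity testing \cite{EKKRV}.

\subsubsection*{Outline of the proof}
In \cite{LZ} the frequencies are summed by means of a bilinear estimate that gains a power of their ratio. Here the gain comes only from the interaction of many scales. We decompose $f$ into atoms and argue by duality. Failure of the endpoint estimate then produces a measure $\mu$ which has density at least $\kappa$ at too many scales, contrary to Theorem~\ref{thm:packing}.

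To prove Theorem~\ref{thm:packing}, we write the spheres as graphs $u=\phi_z(\theta)$ and restrict them to lines in the variable $\theta$. This is why the exponents do not depend on $d$. We obtain weighted circular arcs whose heights have bounded density for $\theta$ in a set $G$. The main step is to show that few of these arcs cross each other near a typical $\theta\in G$. Arcs that do not cross have parameters on a Lipschitz curve, and this is incompatible with (b).

For the main step we consider the probability that, within $m$ consecutive scales, the heights reach density $\Theta$ and many arcs cross on an interval where $G$ has density $g$. We maximize this probability times $m^{-\sigma}(\Theta g)^a$, with $a$ large and $\sigma$ small. At the maximum the heights are almost uniformly distributed. A continuity argument then gives crossings which take place before the density can drop. Moving $\theta$ towards these crossings increases either $g$ or $\Theta$, which contradicts maximality.

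\subsection*{Organization}
Section~\ref{sec:prelim} contains elementary lemmas. The estimate for arcs is stated in Section~\ref{sec:arcs} and proved in Section~\ref{sec:core}. Theorems~\ref{thm:packing} and~\ref{thm:main} are proved in Sections~\ref{sec:packing} and~\ref{sec:spherical}.

\subsection*{Notation}
The side of a cube $Q$ is $\ell(Q)$, and $cI$ is the concentric dilate of an interval or cube $I$. We write $M$ for the uncentered Hardy--Littlewood maximal operator. Every finite family of intervals has a subfamily with the same union and overlap at most two. We use this fact and Vitali's lemma without comment. In Sections~\ref{sec:prelim}--\ref{sec:core} all constants are absolute.

\section{Preliminary estimates}\label{sec:prelim}

We need a covering lemma, two facts about circular arcs, and a lemma on the density of a subset of the line.

\begin{lemma}[A covering lemma]\label{lem:cover}
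Let $S$ be a finite set, and for $z\in S$ let $v_z$ be a compact interval of positive length containing a point $u(z)$. There is a subfamily of total length $O(|\bigcup_zv_z|)$ such that each $u(z)$ lies in a selected interval $v$ with $|v_z|\le2|v|$.
\end{lemma}

\begin{proof}
Treat the classes $2^{-n}\le|v_z|<2^{1-n}$ in order of increasing $n$. In class $n$, take the intervals whose points $u(z)$ are not yet covered, and select a subfamily with the same union and overlap at most two. Call a selected interval new if it misses all intervals selected from earlier classes. The new intervals have overlap at most two. Any other selected interval of class $n$ contains an endpoint of a component of the union of the earlier selections. The number of these components is at most the number of new intervals in earlier classes. Summing a geometric series completes the proof.
\end{proof}

By an \emph{arc} we mean a function $\phi$ on $[-1/4,1/4]$ whose graph lies on a circle, with $|\phi'|\le1$ and $|\phi''|\le2$. Given a base point $|\theta|\le1/8$, set
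\[
 D_s\psi=\sup_{|t|\le s}|\psi(\theta+t)-\psi(\theta)|.
\]
Two arcs \emph{meet within time $s$} if they agree at a point of $[\theta-s,\theta+s]$. All times below are smaller than a suitable absolute constant.

\begin{lemma}[Differences of arcs]\label{lem:arcs}
Let $\psi$ be the difference of two arcs, $b=\psi'(\theta)$, and $c=\psi''(\theta)/2$. Then
\begin{equation}\label{eq:taylor}
 |\psi(\theta+t)-\psi(\theta)-bt-ct^2|\le\tfrac1{100}(|bt|+|c|t^2),
\end{equation}
and the following hold.
\begin{enumerate}
\item[(i)] $D_s\psi\simeq|b|s+|c|s^2\simeq\max_\pm|\psi(\theta\pm s)-\psi(\theta)|\simeq s\sup_{|t|\le s}|\psi'(\theta+t)|$.
\item[(ii)] If $\psi(\theta+t)<\psi(\theta)$ for some $|t|\ge s$, and $\psi(\theta\pm s/2)\ge\psi(\theta)-h$ for both signs, then $D_s\psi\lesssim h$.
\end{enumerate}
\end{lemma}

\begin{proof}
Arcs satisfy $\phi'''=3\phi'(\phi'')^2/(1+(\phi')^2)$. Hence $|\psi'''|\lesssim|\psi'|+|\psi''|\lesssim|b|+|c|$ by Gronwall's inequality. This gives \eqref{eq:taylor} and (i). For (ii), choose the sign so that $\pm b\le0$. If $c\le0$, the claim follows at once from \eqref{eq:taylor}. If $c>0$, the first hypothesis gives $cs\le1.03|b|$, and then the second gives $|b|s\le5h$.
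\end{proof}

\begin{lemma}[Two crossing families]\label{lem:families}
There is an absolute constant $\Lambda\ge1$ with the following property. Let $B_1,B_2$ be finite weighted families of arcs. Suppose that every $\phi_1\in B_1$ meets every $\phi_2\in B_2$ within a short time, and that $h/10\le\phi_2(\theta)-\phi_1(\theta)\le h$. Let $T$ be the least time within which some such pair meets. Then $D_T(\phi_2-\phi_1)\lesssim h$ for all pairs. Moreover, some arc of one family meets, within time $\Lambda T$, at least half of the other family by weight.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:arcs}(ii), a pair which first meets at a time $\ge s$ has $D_s\lesssim h$. This proves the first claim. A pair $\phi_1,\phi_2$ meeting within time $T$ has $D_{\Lambda T}\gtrsim\Lambda h$. If the second claim fails, we find first $\phi_3\in B_1$ and then $\phi_4\in B_2$ such that none of the pairs $(\phi_3,\phi_2)$, $(\phi_3,\phi_4)$, $(\phi_1,\phi_4)$ meets within time $\Lambda T$. Then $D_{\Lambda T}(\phi_2-\phi_1)\lesssim h$, which is false for large $\Lambda$.
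\end{proof}

Fix a measurable set $G\subset[-1/8,1/8]$ and small numbers $\alpha,\eps>0$. For an interval $I$ put $\den(I)=|G\cap I|/|I|$. Given $g>0$, we call $I$ \emph{$g$-rich} if at least one of the following holds:
\begin{enumerate}
\item[(R1)] $\den(I)\ge(1-100\eps)g$;
\item[(R2)] $I$ meets an interval $X$ with $\eps|I|\le|X|\le100|I|$ and $\den(X)\ge(1+\eps)g$.
\end{enumerate}
A time $s\in[0,\alpha]$ is \emph{$g$-admissible at $\theta$} if $[\theta-r,\theta+r]$ is $g$-rich for all $0<r\le\eps^2s$. This property persists when $g$ decreases.

We use the rising sun lemma in the following form \cite{KLS}. If $\den(I)\le\gamma<1$, there are subintervals of $I$ with disjoint interiors, each of density exactly $\gamma$, which cover almost all of $G\cap I$.

\begin{lemma}[Admissible times]\label{lem:adm}
If $\den(X)\ge g$, there is a subset of $G\cap X$ of measure at least $\frac\eps2|G\cap X|$ at whose points every $s\le\min\{\alpha,200|X|/\eps\}$ is $g$-admissible.
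\end{lemma}

\begin{proof}
We may assume that $g=\den(X)$, and we need only consider $r\le|X|/100$. Suppose first that $(1+2\eps)g<1$. Let $X'$ range over the rising sun intervals of density $(1+2\eps)g$. They cover $X$ except for a set $V$ with $|V|\le2\eps|X|$. Let $\Gamma$ consist of the points of $X$ where $M\one_V\le40\eps$, whose distance from $\partial X$ exceeds $|X|/10$, and whose distance from $\partial X'$ exceeds $|X'|/100$ for every $X'$. Then $|\Gamma|\ge0.66|X|$, so the intervals $X'$ meeting $\Gamma$ have total length at least $|X|/2$.

From each of them remove the maximal dyadic subintervals of density less than $(1+\eps)g$. A subset of $G$ of measure at least $\eps g|X'|$ remains. Let $\theta$ belong to it, and let $I=[\theta-r,\theta+r]$. If $r\le|X'|$, a dyadic subinterval of $X'$ containing $\theta$ gives (R2). If $r>|X'|$, then $I$ contains $X'$ and so meets $\Gamma$. Hence $I\subset X$, $|I\cap V|\le40\eps|I|$, and every rising sun interval meeting $I$ has length at most $100|I|$. If one of them has length at least $\eps|I|$, we have (R2). Otherwise those contained in $I$ have total length at least $(1-42\eps)|I|$, and we have (R1).

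If $(1+2\eps)g\ge1$, put $V=X\setminus G$ and define $\Gamma$ by the first two conditions. Then (R1) holds for all the required intervals centered in $\Gamma\cap G$.
\end{proof}

\section{A non-crossing estimate for circular arcs}\label{sec:arcs}

Let $\lambda>0$ be small and put $\alpha=\lambda^3$. Let $Z$ be a finite set with a measure $\mu$, and let $\phi_z$, $z\in Z$, be arcs. Suppose that we have partitions of $Z$ indexed by $j=0,\dots,J$, each refining the preceding one. We denote by $Q_j(z)$ the \emph{cell} of the $j$-th partition containing $z$. Each cell carries a number $\delta_j(z)>0$, and we assume that
\begin{equation}\label{eq:cells}
 \delta_{j+1}\le\lambda^{20}\delta_j,\qquad
 \|\phi_z-\phi_{z'}\|_{C^1}\le\delta_j(z)\quad\text{for }z'\in Q_j(z).
\end{equation}
When $\theta\in G$ is understood, we write $u(z)=\phi_z(\theta)$. For $S\subset Z$ and a compact interval $v$, set
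\begin{gather*}
 \mu(S;v)=\mu\{z\in S:u(z)\in v\},\\
 \mu_k(S;v)=\mu\{z\in S:u(z)\in v,\ \delta_k(z)\le|v|\}.
\end{gather*}
We call $(\theta,z)$ \emph{regular} if $\mu(Q_j(z))\ge\lambda\delta_j(z)$ for all $j$, and
\[
 \mu(Z;v)\le\lambda^{-1}|v|\qquad\text{whenever }u(z)\in v,\ |v|\ge\delta_J(z).
\]
On triples $(j,\theta,z)$ with $0\le j<J$ we use the product $\PP$ of normalized counting measure, Lebesgue measure on $G$, and $\mu/\mu(Z)$. When $j$ and $\theta$ are fixed, we identify a set of triples with its section in $Z$. Our standing assumption is
\begin{equation}\label{eq:standing}
 \lambda\le1/K_0,\qquad J\ge\lambda^{-K_0},\qquad
 \PP\{(\theta,z)\text{ is not regular}\}\le\lambda^{K_0},
\end{equation}
where $K_0$ is a sufficiently large absolute constant.

\begin{proposition}\label{prop:nocross}
Let $m_0=\lceil\lambda^{-10}\rceil$. There is a set $\mathcal E$ of triples, containing the irregular ones, with $\PP(\mathcal E)\le\lambda^3$ and the following property. Let $j<J-m_0$, $\theta\in G$, and $z,z'\notin\mathcal E$. If $Q_j(z)=Q_j(z')$ and
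\[
 |u(z)-u(z')|\ge\max\{\delta_{j+m_0}(z),\delta_{j+m_0}(z')\},
\]
then $\phi_z$ and $\phi_{z'}$ do not meet within time $\alpha$.
\end{proposition}

We deduce this from an estimate with more parameters. Let $0<g\le2$ and $u(z)\le u(z')$. We say that $z$ and $z'$ \emph{$g$-approach} each other if
\begin{equation}\label{eq:approach}
 \phi_{z'}(\theta+t)-\phi_z(\theta+t)\le\Big(\frac12-\frac g{10}\Big)\big(u(z')-u(z)\big)
\end{equation}
for some $t$ such that $|t|$ is $g$-admissible at $\theta$. This holds in particular if the arcs meet within a $g$-admissible time. The term $g/10$ allows us to absorb small perturbations by decreasing $g$.

Let $c_1>0$ be a small absolute constant and let $j<k$. We call $z$ a \emph{$(\Theta,g)$-witness for the block $[j,k]$} at $\theta$ if there are intervals $w,w'$ containing $u(z)$, of length at least $\delta_k(z)$, such that
\begin{enumerate}
\item[(W1)] $\mu(Q_j(z);w)\ge\Theta|w|$;
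\item[(W2)] $\mu(B_z)\ge c_1\Theta|w'|$, where $B_z$ is the set of $z'\in Q_j(z)$ which $g$-approach $z$ and satisfy $u(z')\in w'$ and $\delta_k(z')\le|w'|$.
\end{enumerate}
A witness for a block is a witness for every larger block. Let $P(m,\Theta,g)$ be the measure of the set of regular triples with $j\le J-m$ for which $z$ is a $(\Theta,g)$-witness for $[j,j+m]$.

\begin{proposition}\label{prop:witness}
There are absolute constants $a\ge20$ and $0<\sigma<1$ such that
\[
 P(m,\Theta,g)\,m^{-\sigma}(\Theta g)^a\le\lambda^{11a}
\]
for all $1\le m\le J$, $\Theta>0$, and $0<g\le2$.
\end{proposition}

The next lemma is used in the proofs of both propositions.

\begin{lemma}\label{lem:between}
Fix $\theta\in G$ and $j<k$.
\begin{enumerate}
\item[(i)] Suppose that $z$ and $z'\in Q_j(z)$ $g$-approach each other, and let $v$ be the interval joining $u(z)$ and $u(z')$. Suppose that $|v|\ge\delta_k(z),\delta_k(z')$ and $\mu_k(Q_j(z);v)\ge\rho|v|$. Then one of $z,z'$ satisfies \textup{(W2)} with $\rho/2$ in place of $c_1\Theta$. In particular it is a $(\rho,g)$-witness.
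\item[(ii)] Suppose that for each $z\in S$ there is an interval $v_z\subset\Omega$ containing $u(z)$, with $|v_z|\ge2\delta_k(z)$ and $\mu_k(S;v_z)\le\rho|v_z|$. Then $\mu(S)\lesssim\rho|\Omega|$.
\end{enumerate}
\end{lemma}

\begin{proof}
Both sides of \eqref{eq:approach} are additive. Hence every $\zeta$ with $u(\zeta)\in v$ $g$-approaches $z$ or $z'$, which proves (i). For (ii), apply Lemma~\ref{lem:cover} and note that $|v_z|\le2|v|$ implies $\delta_k(z)\le|v|$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:nocross}]
Put $k=j+m_0+1$. Besides the irregular triples, $\mathcal E$ has three parts. The first consists of the regular $(\lambda^5,\lambda^5)$-witnesses for $[j,k]$. It has measure at most $\lambda^4$ by Proposition~\ref{prop:witness}. The second consists of the triples for which $\alpha$ is not $\lambda^5$-admissible at $\theta$. Such a $\theta$ is the center of an interval of density less than $\lambda^5$, so this part has measure at most $2\lambda^5$. The third consists of the regular triples for which
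\[
 \mu_k(Q_j(z);v)<\lambda^5|v|
\]
for some $v\ni u(z)$ with $\delta_{k-1}(z)\le|v|\le\delta_j(z)$. By Lemma~\ref{lem:between}(ii), its mass in a cell $Q_j(z)$ is $O(\lambda^5\delta_j(z))=O(\lambda^4\mu(Q_j(z)))$. The conclusion now follows from Lemma~\ref{lem:between}(i).
\end{proof}

\section{Proof of the witness estimate}\label{sec:core}

In this section we prove Proposition~\ref{prop:witness}. An absolute constant $C_0\ge1$, depending only on Lemmas~\ref{lem:arcs} and~\ref{lem:families}, appears in Section~\ref{sec:mobile}. We then choose
\[
 c_1,\quad\eps,\quad\eta,\quad\tau,\quad1/a,\quad1/L,\quad\sigma,\quad1/K_0
\]
in this order, each sufficiently small in terms of the preceding ones, with $L$ an integer. Implicit constants may depend on $c_1$ and $\eps$, but not on the later parameters unless indicated.

\subsection{Extremal parameters}
Suppose that the proposition fails. A regular witness has $\Theta\le\lambda^{-1}$, so the supremum of $P(m,\Theta,g)m^{-\sigma}(\Theta g)^a$ is finite. Fix $m,\Theta,g$ which attain it up to a factor $1+\tau$, and put $P=P(m,\Theta,g)$. Then
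\begin{equation}\label{eq:sizes}
 \Theta g\ge\lambda^{11}/2,\qquad\Theta\ge\lambda^{12},\qquad
 P\ge\lambda^{13a},\qquad m\le\lambda^{-13a/\sigma}.
\end{equation}
Let $m^*=(L+2)m$. By \eqref{eq:standing}, both $m^*/J$ and the measure of the irregular triples are at most $\lambda^{20}P$. From now on $j\le J-m^*$, and we write
\[
 Q^i=Q_{j+im},\qquad\delta^i=\delta_{j+im},\qquad\delta^*=\delta_{j+m^*}.
\]
Let $W^*(\Theta',g')$ be the set of triples, regular or not, which are $(\Theta',g')$-witnesses for the \emph{long block} $[j,j+m^*]$. By the choice of the parameters,
\begin{equation}\label{eq:extremal}
 \PP(W^*(\Theta',g'))\le(1+2\tau)\Big(\frac{\Theta g}{\Theta'g'}\Big)^aP+\lambda^{20}P.
\end{equation}
For $0\le i<L$, let $W_i$ be the set of regular $(\Theta,g)$-witnesses for the block $[j+im,j+(i+1)m]$. Then $\PP(W_i)\ge(1-\lambda)P$.

For $z\in W_i$, let $B_z'$ be the set of $z'\in B_z$ with $|u(z')-u(z)|>\lambda^3\Theta|w'|$. By regularity, \eqref{eq:cells}, and \eqref{eq:sizes},
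\begin{equation}\label{eq:trim}
\begin{gathered}
 \mu(B_z')\ge(c_1-2\lambda^2)\Theta|w'|,\\
 |u(z')-u(z)|\ge2\max\{\delta^*(z),\delta^*(z')\}\qquad(z'\in B_z').
\end{gathered}
\end{equation}

Let $\cA$ be the union, for each $j$ and $\theta$, of the cells $Q^2(z)$ with $z\in W_0$. If $\zeta$ lies in such a cell, then $|\phi_\zeta-\phi_z|\le\lambda^{20}\min\{|w|,|w'|\}$. By \eqref{eq:sizes}, every point of $B_z'$ then $(1-\lambda)g$-approaches $\zeta$. Enlarging $w$ and $w'$ slightly, we see that $\cA\subset W^*((1-\lambda)\Theta,(1-\lambda)g)$. This set also contains every $W_i$, so \eqref{eq:extremal} gives
\begin{equation}\label{eq:typical}
 P/2\le\PP(\cA)\le2P,\qquad\PP(\cA\setminus W_i)\le4\tau P\qquad(0\le i<L).
\end{equation}

\subsection{An upper bound for the density}
We call a triple of $\cA$ \emph{tame} if
\begin{equation}\label{eq:tame}
 \mu(Q^0(z);v)\le(1+\tau)\Theta|v|\qquad\text{whenever }u(z)\in v,\ |v|\ge\delta^{L-3}(z).
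\end{equation}

\begin{lemma}\label{lem:tame}
The triples of $\cA$ which are not tame have measure $O(\tau P)$.
\end{lemma}

\begin{proof}
Put $\Theta_0=(1+\tau/2)\Theta$ and $\Theta_l=2^l\Theta$ for $l\ge1$. Fix $j$, $\theta$, and a cell $Q=Q^{L-2}(z_0)\subset\cA$ with $z_0$ not tame. Every point of $Q$ satisfies (W1) for the long block with $\Theta_0$. Let $S=Q\cap W_{L-2}\cap W_{L-1}$. We claim that
\begin{equation}\label{eq:transport}
 \mu(S)\le\tfrac12\mu(Q)+C\sum_{0\le l,\ 2^l\le1/(\lambda\Theta)}2^l\mu\big(Q\cap W^*(\Theta_l,g)\big).
\end{equation}
This bounds $\mu(Q)$ by $2\mu(Q\setminus S)$ plus twice the last term. The lemma then follows from \eqref{eq:typical} and \eqref{eq:extremal}, since $a$ is large in terms of $\tau$.

For $z\in S$, take $w$ from its membership in $W_{L-2}$, and $w',B_z'$ from its membership in $W_{L-1}$. Let $\rho(z)$ be the minimum of $\mu_{j+m^*}(Q;v)/|v|$ over the intervals $v$ joining $u(z)$ to a point of $u(B_z')$. These intervals lie in $w'$. They have length at most $\delta^{L-1}(z)\le|w|$, so they also lie in $3w$. By (W1), the union of the intervals $3w$ has measure $O(\mu(Q)/\Theta)$. By Lemma~\ref{lem:between}(ii) and \eqref{eq:trim}, the points with $\rho(z)<4c_1\Theta$ have mass at most an absolute constant times $c_1\mu(Q)$, hence at most $\mu(Q)/2$.

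Divide the other points into the classes $S_0=\{4c_1\Theta\le\rho<2\Theta\}$ and $S_l=\{\Theta_l\le\rho<2\Theta_l\}$, $l\ge1$. By regularity, $\rho\le\lambda^{-1}$. If $z\in S_l\setminus W^*(\Theta_l,g)$, then $B_z'\subset W^*(\Theta_l,g)$ by Lemma~\ref{lem:between}(i). Hence the intervals $w'$ of these points have a union of measure $O(\mu(Q\cap W^*(\Theta_l,g))/\Theta)$. Applying Lemma~\ref{lem:between}(ii) again, we obtain \eqref{eq:transport}.
\end{proof}

\subsection{Crossings that can be moved}\label{sec:mobile}
Let $6\le i\le L-13$. We call a triple of $\cA$ \emph{$i$-mobile} if there are $h>0$, a $g$-rich interval $I$ centered at $\theta$ with $|I|\le2\eps^2\alpha$, and a set $B\subset Q^{i-4}(z)\setminus Q^{i+9}(z)$, such that
\begin{enumerate}
\item[(M1)] $\mu(B)\ge\Theta h/50$, and $\delta^*\le h$ on $B\cup\{z\}$;
\item[(M2)] for $z'\in B$, the arcs $\phi_z,\phi_{z'}$ meet in $I$, and $|\phi_z'-\phi_{z'}'|\le C_0h/|I|$ on $201I$;
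\item[(M3)] at every base point $\theta'\in201I$, $z$ satisfies (W1) for the long block with $(1-\eps/10)\Theta$.
\end{enumerate}

\begin{lemma}\label{lem:many}
For each $i$ in this range, the $i$-mobile triples have measure at least $\tau P$.
\end{lemma}

\begin{proof}
Suppose not. Below, $k$ ranges over $i-4\le k\le i+6$. Let $F_0$ be the set of tame triples which lie in all these $W_k$ and are not $i$-mobile. Then $\PP(\cA\setminus F_0)\lesssim\tau P$.

\emph{A lower bound for the density.}
We show that, outside a set of measure $O(\sqrt\tau P)$, the points of $F_0$ satisfy
\begin{equation}\label{eq:lower}
 \mu(Q^k(z);v)\ge(1-\sqrt\tau)\Theta|v|
\end{equation}
for all intervals $v$ with endpoint $u(z)$ and $\delta^{i+9}(z)\le|v|\le10\delta^{k+2}(z)$.

Fix a cell $Q^k\subset\cA$. By symmetry it suffices to consider the points of $F_0\cap Q^k$ for which \eqref{eq:lower} fails on an interval $v_z$ with left endpoint $u(z)$. Apply Lemma~\ref{lem:cover} to their intervals $w$ from $W_k$. The selected intervals have total length $O(\mu(Q^k)/\Theta)$, and each point is assigned to a selected $w\ni u(z)$ with $|v_z|\le20\lambda^{20}|w|$. Among the intervals $v_z$ assigned to $w$, choose disjoint ones $v_1<\dots<v_n$ whose triples cover the rest.

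Split $w$ into $v_1,\dots,v_{n-1}$ and the intervals between and around them. Each of the latter has an endpoint at the left end of some $v_r$, where \eqref{eq:tame} applies after lengthening the interval by at most $\lambda^{20}|v_r|$. Hence
\[
 \Theta|w|\le\mu(Q^k;w)\le(1+2\tau)\Theta|w|-\sqrt\tau\,\Theta\sum_{r<n}|v_r|.
\]
Thus $\sum_r|v_r|\lesssim\sqrt\tau|w|$. By \eqref{eq:tame} for the intervals $3v_r$, the points assigned to $w$ have mass $O(\sqrt\tau\,\Theta|w|)$. This proves the claim. Let $F_0'\subset F_0$ be the set where \eqref{eq:lower} holds for all $k$.

\emph{Separation of cells.}
Fix a cell $Q=Q^{i-4}\subset\cA$. Call $z\in Q$ \emph{stray} if there is $z'\in F_0'\cap Q$ with $z\notin Q^k(z')$ and $|u(z)-u(z')|\le\delta^{k+2}(z')$. Let $v_z$ be the interval with center $u(z')$ and radius $\delta^{k+2}(z')$. For fixed $k$, apply Lemma~\ref{lem:cover} to these intervals. By \eqref{eq:lower}, the selected ones have total length $O(\mu(Q)/\Theta)$.

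Let $v$ be selected, and let $Q'$ be the corresponding cell $Q^k(z')$. By \eqref{eq:tame} and \eqref{eq:lower}, $\mu(Q\setminus Q';5v)\lesssim\sqrt\tau\,\Theta|v|$. This bounds the stray points assigned to $v$ which lie outside $Q'$. If such a point $z$ lies in $Q'$, then $v_z\subset5v$, and the cell corresponding to $v_z$ is not $Q'$. So $\mu(Q;v_z)\lesssim\mu(Q\setminus Q';v_z)$, and these points also have mass $O(\sqrt\tau\,\Theta|v|)$. In all, the stray points have mass $O(\sqrt\tau\mu(Q))$.

Remove them from $F_0'$ to obtain $F_1$. For $z,z'\in F_1\cap Q$ we now have
\begin{equation}\label{eq:separate}
 |u(z)-u(z')|\le\delta^{k+2}(z')\quad\Longrightarrow\quad Q^k(z)=Q^k(z'),
\end{equation}
and consequently
\begin{equation}\label{eq:ahead}
 \delta^{k+2}(z')\le\max\{|u(z)-u(z')|,\delta^k(z)\}.
\end{equation}
For $n=1,2$, let $F_{n+1}$ be the set of $z\in F_n$ such that
\begin{equation}\label{eq:dense}
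 \mu(Q^{i-4}(z)\setminus F_n;v)\le\eta\Theta|v|\qquad\text{whenever }u(z)\in v,\ |v|\ge\delta^{L-3}(z).
\end{equation}
By \eqref{eq:tame}, $\PP(\cA\setminus F_3)\lesssim\eta^{-2}\sqrt\tau P$. Hence there is a triple $(j,\theta,z_1)\in F_3$. We fix it, put $Q=Q^{i-4}(z_1)$, and consider only points of $Q$.

\emph{The continuity argument.}
Since $z_1\in W_i$, (W2), \eqref{eq:tame}, and \eqref{eq:dense} give a point $z_2\in F_2\cap Q^i(z_1)$ which $g$-approaches $z_1$, with $|u(z_1)-u(z_2)|\ge c_1|w'|/10$. Let $s=|t|>0$ be the admissible time in \eqref{eq:approach}. From now on $w$ denotes the interval joining $u(z_1)$ and $u(z_2)$, and
\[
 F=\{z\in F_2\cap Q:u(z)\in w\}.
\]
We have $\delta^{i+2}(z_1)\le|w|\le\delta^i(z_1)$. By \eqref{eq:separate} and \eqref{eq:ahead},
\begin{equation}\label{eq:range}
 \delta^{i+4}(z)\le|w|\le\delta^{i-2}(z)\qquad(z\in F).
\end{equation}
By \eqref{eq:lower} and \eqref{eq:dense}, $\mu(F)\ge(1-2\eta)\Theta|w|$. Let $s_0$ be the largest number $\le\eps^2s/\Lambda$ such that
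\begin{equation}\label{eq:coherent}
 D_{s_0}(\phi_z-\phi_{z_1})\le\sqrt\eta\,|w|\qquad(z\in F).
\end{equation}
We will improve the right-hand side to $C\eta|w|$.

\emph{Neighboring arcs stay in order.}
Let $z\in F$, $u=u(z)$, and $e(z)=\alpha\delta^{i+4}(z)$. Say that $\zeta$ \emph{sinks} if $\phi_\zeta<\phi_z-e(z)$ somewhere on $[\theta-s_0,\theta+s_0]$. We claim that
\begin{equation}\label{eq:sink}
 \mu\{\zeta\in Q:u\le u(\zeta)\le u+h,\ \zeta\text{ sinks}\}\le\Theta h/4
\end{equation}
for $\delta^{i+6}(z)/10\le h\le2\eta|w|$. By \eqref{eq:cells}, points of $Q^{i+4}(z)$ with $u(\zeta)\ge u$ do not sink. So for $h\le\delta^{i+6}(z)$ the claim follows from \eqref{eq:lower} and \eqref{eq:tame}.

Suppose that $h>\delta^{i+6}(z)$, and that \eqref{eq:sink} holds for $h/10$ but not for $h$. Let $B_1$ consist of the points of $F_1$ with heights in $[u,u+h/10]$ that do not sink. Let $B_2$ consist of those with heights in $[u+h/5,u+h]$ that sink. By \eqref{eq:tame}, \eqref{eq:dense}, and \eqref{eq:lower} with $k=i-4$, both sets have mass at least $\Theta h/25$. Every arc of $B_1$ meets every arc of $B_2$ within time $s_0$. Lemma~\ref{lem:families} gives $T\le s_0$, a point $\zeta$ of one set, and a subset $B$ of the other, of mass at least $\Theta h/50$, whose arcs meet $\phi_\zeta$ in $I=[\theta-\Lambda T,\theta+\Lambda T]$.

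We check that $\zeta$ is $i$-mobile. The interval $I$ is $g$-rich because $\Lambda T\le\eps^2s$. By \eqref{eq:ahead}, $\delta^{i+8}\le h$ on $B_1\cup B_2$. This gives (M1) and $B\cap Q^{i+9}(\zeta)=\emptyset$. Lemmas~\ref{lem:families} and~\ref{lem:arcs}(i) give (M2) with an absolute constant $C_0$.

An arc of $B_2$ cannot reach $\phi_z-e(z)$ before time $T$. By Lemmas~\ref{lem:arcs}(ii) and~\ref{lem:families}, it follows that
\[
 D_T(\phi_\zeta-\phi_z)\lesssim h+e(z)\lesssim\eta|w|.
\]
Combine this with \eqref{eq:coherent} and Lemma~\ref{lem:arcs}(i). At every $\theta'\in201I$, the heights of $F\cup\{\zeta\}$ lie in an interval of length $(1+C\sqrt\eta)|w|$. This gives (M3). Since $\zeta\in F_1$ is not $i$-mobile, we have a contradiction, and \eqref{eq:sink} follows by induction.

The same argument applies to arcs below $\phi_z$ that rise above $\phi_z+e(z)$. Let $z,z'\in F$ lie in different cells $Q^{i+4}$, with $0\le u(z')-u(z)\le2\eta|w|$. By \eqref{eq:separate}, the difference of heights exceeds $\delta^{i+6}(z)$ and $\delta^{i+6}(z')$. By \eqref{eq:lower} and the two versions of \eqref{eq:sink}, some arc between them stays above $\phi_z-e(z)$ and below $\phi_{z'}+e(z')$. Writing $f_t(z)=\phi_z(\theta+t)-\phi_z(\theta)$, we obtain
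\begin{equation}\label{eq:step}
 f_t(z')\ge f_t(z)-\big(u(z')-u(z)\big)-e(z)-e(z')\qquad(|t|\le s_0).
\end{equation}

\emph{Summation over cells.}
Now let $z,z'\in F$ be arbitrary with $u(z)\le u(z')$. We travel from $z$ to $z'$ through the points of $F$ with heights in $[u(z),u(z')]$. We alternately move to the highest such point of the current cell $Q^{i+4}$, and step to the next higher point. No cell is entered twice, and by \eqref{eq:separate} we end in the cell of $z'$. A move inside a cell changes $f_t$ by at most the number $e$ of that cell. By \eqref{eq:range} and regularity, these numbers have sum at most
\[
 \alpha\lambda^{-1}\mu(Z;3w)\le3\lambda|w|.
\]

The steps cross disjoint open intervals containing no heights of $F$. By \eqref{eq:separate} and \eqref{eq:lower}, such an interval $v$ has $\mu(Q;v)\ge\Theta|v|/2$; the mass at its endpoints is negligible by \eqref{eq:tame}. By \eqref{eq:dense} for $z_1$, the steps therefore have total length at most $2\eta|w|$. Summing \eqref{eq:step} gives
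\begin{equation}\label{eq:monotone}
 f_t(z')\ge f_t(z)-3\eta|w|\qquad(|t|\le s_0).
\end{equation}

By \eqref{eq:approach}, \eqref{eq:monotone}, and Lemma~\ref{lem:arcs}(ii), $D_{s_0}(\phi_{z_2}-\phi_{z_1})\lesssim\eta|w|$. Every $z\in F$ lies between $z_1$ and $z_2$, so \eqref{eq:monotone} gives $D_{s_0}(\phi_z-\phi_{z_1})\lesssim\eta|w|$. This improves \eqref{eq:coherent}, and therefore $s_0=\eps^2s/\Lambda$. But then $D_s(\phi_{z_2}-\phi_{z_1})\lesssim\eta|w|$ by Lemma~\ref{lem:arcs}(i), whereas \eqref{eq:approach} gives $D_s(\phi_{z_2}-\phi_{z_1})\ge|w|/2$. This contradiction proves the lemma.
\end{proof}

\subsection{Moving the base point}\label{sec:move}
The following lemma contradicts Lemma~\ref{lem:many} when $a$ is large in terms of $\tau$ and $L$ is large in terms of $a$. It therefore completes the proof of Proposition~\ref{prop:witness}.

\begin{lemma}\label{lem:few}
With a constant $C(a)$ independent of $L$,
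\[
 \sum_i\PP\{i\text{-mobile triples}\}\lesssim\big(Le^{-\eps a/2}+C(a)\big)P.
\]
\end{lemma}

\begin{proof}
Let $O$ be the union of the irregular triples and the sets
\[
 W^*\big((1-\eps/10)\Theta,(1+\eps)g\big),\qquad W^*(100\Theta,g/12),
\]
the first being omitted if $(1+\eps)g>1$. Let $O'=W^*(\Theta/2,g/2)$. By \eqref{eq:extremal},
\begin{equation}\label{eq:O}
 \PP(O)+8^{-a}\PP(O')\lesssim e^{-\eps a/2}P.
\end{equation}
Fix $j,z,i$, and denote the sections of $O,O',\cA$ in the variable $\theta$ by $O_z,O_z',\cA_z$. The set $\cA_z$ depends only on $Q^2(z)$. For each $i$-mobile $\theta$ fix $I,h,B$ as in the definition. We divide these $\theta$ into three groups.

\emph{Intervals satisfying \textup{(R2)}.}
Take $X$ as in (R2), with $X=I$ if $\den(I)\ge(1+\eps)g$. At every $\theta'\in X$ the arcs of $B$ are within $101C_0h$ of $\phi_z$, and they meet it within time $101|I|$. By (M1), (M3), and Lemma~\ref{lem:adm}, $|O_z\cap X|\ge\frac\eps2|G\cap X|$. Thus either $|G\cap I|\lesssim|O_z\cap I|$, or $|G\cap I|\le2g|I|\lesssim|O_z\cap201I|$. By the covering lemmas, the first group has measure $O(|O_z|)$.

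The remaining intervals satisfy (R1), and $\den(I),\den(3I)<(1+\eps)g$.

\emph{Intervals with $|\cA_z\cap I|\le8^{-a}g|I|$.}
The same reasoning with $X=I$ gives $g|I|\lesssim|O_z'\cap I|$. Since mobile triples lie in $\cA$, the second group has measure $O(8^{-a}|O_z'|)$.

\emph{The remaining intervals.}
For these, $G\cap3I\subset H_z$, where $H_z$ is the union of the sets $G\cap X$ over all intervals $X$ with $|\cA_z\cap X|>8^{-a}|G\cap X|/6$. The corresponding set $H$ of triples has $\PP(H)\lesssim8^aP$. By Vitali's lemma, the third group has measure $O(\sum g|I|)$, the sum being over a family with disjoint intervals $3I$. Fix one such $I$.

If $(1+\eps)g<1$, let $V\subset I$ be the complement of the rising sun intervals of density $(1+\eps)g$. Otherwise let $V=I\setminus G$, and use no rising sun intervals. In both cases $|V|\le101\eps|I|$. Subdivide $I$ dyadically, and stop at $Y$ when one of the following holds:
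\begin{enumerate}
\item[(1)] $|O_z\cap3Y|\ge\eps g|Y|/16$;
\item[(2)] $Y$ meets a rising sun interval of length at least $|Y|/4$;
\item[(3)] $|Y\cap V|\ge|Y|/4$.
\end{enumerate}
Every interval $Y$ that we visit has $|Y\cap V|\le|Y|/2$, and the rising sun intervals meeting it lie in $3Y$. Hence $\den(3Y)\ge g/12$. By Lemma~\ref{lem:adm}, the time $2|Y|$ is $g/12$-admissible on a set $G_Y\subset G\cap3Y$ with $|G_Y|\ge\eps g|Y|/8$.

Put $h_Y=4C_0h|Y|/|I|$. For each $z'\in B$ choose a point of $I$ where $\phi_{z'}=\phi_z$. Say that $z'$ \emph{reaches} a visited interval $Y$ if this point lies in $Y$ and
\[
 h_Y\ge\delta^*(z,z'):=\max\{\delta^*(z),\delta^*(z')\}.
\]
In that case $|\phi_{z'}-\phi_z|\le h_Y/2$ on $3Y$, by (M2). Let $b_Y$ be the mass of the points reaching $Y$.

If $b_Y\ge100\Theta h_Y$, then $z$ is a $(100\Theta,g/12)$-witness at every point of $G_Y$, so (1) holds. If (2) holds and $b_Y\ge c_1\Theta h_Y$, then (1) holds as well, by (M3) and Lemma~\ref{lem:adm} applied to the rising sun interval. If $Y\ne I$, comparison with the parent of $Y$ gives $b_Y\le200\Theta h_Y$. Therefore, unless $I$ itself satisfies (1), the points reaching a stopping interval have mass at most
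\[
 4C_0\Theta h\Big(\frac{200}{|I|}\sum_{Y\text{ satisfies (1)}}|Y|+c_1+100\cdot404\,\eps\Big).
\]
Since $c_1$ and $\eps$ are small, (M1) leaves two possibilities. In the first, the stopping intervals satisfying (1) have total length $\gtrsim|I|$. Then $g|I|\lesssim|O_z\cap3I|$ by Vitali's lemma. In the second, the points of $B$ which reach no stopping interval have mass at least $\Theta h/100$.

Let $z'$ be such a point, and let $Y$ be the smallest interval it reaches. Then $h_Y<2\delta^*(z,z')$ and $|G_Y\setminus O_z|\ge\eps g|Y|/16$. The set $G_Y\setminus O_z$ is contained in the set $\Gamma(z,z')$ of all $\theta'\in H_z$ such that
\begin{itemize}
\item $(\theta',z)$ is regular and $|\phi_z(\theta')-\phi_{z'}(\theta')|\le\delta^*(z,z')$;
\item $z$ and $z'$ $g/12$-approach each other at $\theta'$.
\end{itemize}
Since $|Y|/h_Y\simeq|I|/h$, in both possibilities we obtain
\begin{equation}\label{eq:flux}
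 g|I|\lesssim|O_z\cap3I|+\frac1\Theta\int_{Q^{i-4}(z)\setminus Q^{i+9}(z)}\frac{|\Gamma(z,z')\cap3I|}{\delta^*(z,z')}\,d\mu(z').
\end{equation}

\emph{Summation.}
We sum \eqref{eq:flux} over $I$ and $i$, and average over $j$ and $z$. The terms involving $O$ and $O'$, from all three groups, are bounded by \eqref{eq:O}. In the last term each pair $(z,z')$ occurs for at most $13$ values of $i$. Assign the pair to the member $\zeta$ with the larger $\delta^*$. Let $2\delta^*(\zeta)\rho(j,\theta',\zeta)$ be the mass of the points assigned in this way to $\zeta$ with $\theta'\in\Gamma(z,z')$. The total contribution is $O(\Theta^{-1}\int\rho\,d\PP)$.

Both members of a pair lie in the same cell $Q^2$, so $\rho$ is supported in $H$. The regularity of $(\theta',z)$ gives $\rho\le\lambda^{-1}$. Finally, $\{\rho\ge\Theta'\}\subset W^*(\Theta',g/12)$; take for $w$ and $w'$ the interval of radius $\delta^*(\zeta)$ about $\phi_\zeta(\theta')$. By \eqref{eq:extremal},
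\[
 \frac1\Theta\int\rho\,d\PP\le\PP(H)+\sum_{1\le2^l\le1/(\lambda\Theta)}2^{l+1}\PP\big(W^*(2^l\Theta,g/12)\big)\le C(a)P.\qedhere
\]
\end{proof}

\section{Proof of the packing theorem}\label{sec:packing}

In this section implicit constants may depend on $d$. Put $\lambda=\kappa^2$ and $J=\lceil\lambda^{-K_0}\rceil$, and suppose that $\sum_{\cS}\mu(Q)>\kappa^{-K_1}|U|$.

\subsection{Reduction to a fixed set of base points}
Discard the maximal cubes of $\cS$; the others have side at most $\kappa^{50}$. Split $U$ into $O(1)$ sets on each of which $(x-y(x))/t(x)$ varies by at most $1/100$. Assign each cube to the set that contributes most to its mass. Passing to one of these sets and its cubes, we may assume that
\[
 \mu(Q)\gtrsim\kappa\,\ell(Q)\quad(Q\in\cS),\qquad\sum_{\cS}\mu(Q)\ge\kappa^{1-K_1}|U|.
\]
In rotated coordinates $x=(\theta,u)\in\R^{d-1}\times\R$ and $y=(y',y_d)$, we then have $|\theta-y'(x)|\le1/50$ and $u=\phi_{z(x)}(\theta)$, where
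\[
 \phi_{(y,t)}(\theta)=y_d+(t^2-|\theta-y'|^2)^{1/2}.
\]

For $Q\in\cS$ let $U_Q(\theta)=\{u:(\theta,u)\in U,\ z(\theta,u)\in Q\}$ and $f_Q=|U_Q|/\mu(Q)$. Then $\int f_Q\,d\theta=1$ and $f_Q\le K:=C/\kappa$. The generation of $Q$ is the number of cubes of $\cS$ strictly containing it. Put $f_n(\theta,z)=f_Q(\theta)$ if $z$ lies in a cube $Q$ of generation $n$, and $f_n=0$ otherwise.

For fixed $\theta$, $K-f_n$ is a nonnegative submartingale with respect to $\mu$. Hence $\int|f_{n+J}-f_n|^2d\mu$ is at most the corresponding increment of $\int(K-f_n)^2d\mu$. It follows that
\[
 \sum_n\iint|f_{n+J}-f_n|^2\,d\mu\,d\theta\le2JK|U|.
\]
If $K_1$ is large, some cube $Q_0$, of generation $n$ say, therefore satisfies
\begin{equation}\label{eq:root}
 \int\!\!\int_{Q_0}|f_{n+J}-f_{Q_0}|^2\,d\mu\,d\theta\le\xi\mu(Q_0),\qquad\xi=\lambda^{3K_0}.
\end{equation}
Let $G=\{f_{Q_0}\ge1/2\}$. After a translation, $G\subset\{|\theta|\le1/10\}$, and $|G|\gtrsim\kappa$. Call the cubes of generation $n+J$ in $Q_0$ leaves. By \eqref{eq:root}, they carry all but $O(\xi\mu(Q_0)/\kappa)$ of the mass of $Q_0$.

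Choose a point $z_R\in z(U)$ in each leaf $R$. Replace $R$ by the $n_0$ translates of $z_R$ by $l\,\ell(R)/n_0$ in the direction $y_d$, $0\le l<n_0$, each with mass $\mu(R)/n_0$. Here $n_0$ is so large that all spacings are smaller than all leaves. We obtain a finite set $Z$ of labeled points, with a measure $\widetilde\mu$. The cubes of generation $n+j$ define the cells $Q_j(z)$. If $\delta_j$ is a large constant times the side of the cube, then \eqref{eq:cells} follows from (b). We claim that
\begin{equation}\label{eq:irreg}
 \int_G\widetilde\mu\{z:(\theta,z)\text{ is not regular}\}\,d\theta\le\lambda^{2K_0}\widetilde\mu(Z).
\end{equation}
A cell can have mass less than $\lambda\delta_j$ only if its cube has lost half of its mass. The union of such cells has mass $O(\xi\mu(Q_0)/\kappa)$.

For the second condition in the definition of regularity, let
\[
 \rho_\theta=\sum_R\frac{\mu(R)}{\ell(R)}\one_{\phi_{z_R}(\theta)+[0,\ell(R)]}=\rho_\theta'+\rho_\theta'',
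\]
where $\rho_\theta'$ is the sum over the leaves with $f_R(\theta)\ge1/4$. By \eqref{eq:root}, $\int_G\|\rho_\theta''\|_1d\theta\le16\xi\mu(Q_0)$. The sets $U_R(\theta)$ are disjoint, and $U_R(\theta)$ lies within $O(\ell(R))$ of $\phi_{z_R}(\theta)$. Hence $\int\rho_\theta'|\psi|\lesssim\int_{U_{Q_0}(\theta)}M\psi$ for every $\psi$. By duality, $\|M\rho_\theta'\|_r^r\lesssim_r|U_{Q_0}(\theta)|$ for $1<r<\infty$. With $H=1/(6\lambda)$, the points violating the second condition have mass at most
\begin{align*}
 \int_{M\rho_\theta>2H}\rho_\theta
 &\le\|\rho_\theta''\|_1+\int_{M\rho_\theta'>H}\rho_\theta'+H|\{M\rho_\theta''>H\}|\\
 &\lesssim_r\|\rho_\theta''\|_1+\lambda^{r-1}|U_{Q_0}(\theta)|.
\end{align*}
Taking $r=3K_0+1$ proves \eqref{eq:irreg}.

\subsection{A Lipschitz curve}
On every line which meets $G$ and is parallel to a coordinate axis of $\R^{d-1}$, the functions $\phi_z$ restrict to arcs. By \eqref{eq:irreg}, in each direction \eqref{eq:standing} fails only for a set of lines of measure at most $\lambda^{K_0}$. We apply Proposition~\ref{prop:nocross} on all other lines. The exceptional sets have total measure $O(\lambda^3)$, which is much less than $|G|$. Hence there are $j<J-m_0$, $\theta\in G$, and a cell $Q_j$, half of whose mass is not exceptional for any of the $d-1$ directions.

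Put $k=j+m_0$. By Vitali's lemma and regularity, there is a set $F$ of such points for which the intervals $[u(z)-\delta_k(z),u(z)+\delta_k(z)]$ are disjoint and
\begin{equation}\label{eq:length}
 \sum_{z\in F}\delta_k(z)\gtrsim\lambda\widetilde\mu(Q_j)\ge\lambda^2\delta_j.
\end{equation}

Let $z,z'\in F$ with $\Delta u=u(z')-u(z)>0$. The function $\psi=\phi_{z'}-\phi_z$ is positive at the points $\theta\pm\alpha e_i$. With $\chi(z)=(t^2-|\theta-y'|^2)^{-1/2}$ we have $\partial_i^2\phi_z=-(1+(\partial_i\phi_z)^2)\chi(z)$. So \eqref{eq:taylor} gives
\[
 \alpha|\nabla\psi(\theta)|+\alpha^2(\Delta\chi)_+\lesssim\Delta u+\alpha^2(\Delta\chi)_-,\qquad\Delta\chi=\chi(z')-\chi(z).
\]
The point $z$ is a Lipschitz function of $(u(z),\nabla\phi_z(\theta),\chi(z))$. Hence, for large $C$, the function $\pi=C(C\alpha^{-2}u-\chi)$ satisfies
\begin{equation}\label{eq:bilip}
 \max\{|z-z'|,|u(z)-u(z')|\}\le|\pi(z)-\pi(z')|\le\lambda^{-7}|z-z'|
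\end{equation}
on $F$. We extend the inverse of $\pi|_F$ to a $1$-Lipschitz map $\Phi:\R\to\R^{d+1}$.

\subsection{Gaps in the curve}
For $j\le l\le k$, let $V_l$ be the union of the intervals $v_l(z)$ with center $\pi(z)$ and radius $\delta_l(z)$, $z\in F$. By \eqref{eq:length} and \eqref{eq:bilip}, $|V_j|\lesssim\lambda^{-7}\delta_j$ and $|V_k|\gtrsim\lambda^2\delta_j$. We show that
\begin{equation}\label{eq:gaps}
 |V_{l+1}|\le(1-\lambda^8)|V_l|\qquad(j\le l<k).
\end{equation}
Since $k-j\ge\lambda^{-10}$, this is a contradiction and proves Theorem~\ref{thm:packing}.

Call $v_l(z)$ locally maximal if it meets no $v_l(z')$ of more than twice its length. Every $v_l(z')$ lies in a bounded dilate of a locally maximal interval. By Vitali's lemma it suffices to prove that $|v\setminus V_{l+1}|\gtrsim\lambda^7|v|$ for each locally maximal $v=v_l(z)$.

Put $\delta=\delta_l(z)$. If $v_{l+1}(z')$ meets $v$, then $\delta_l(z')\le2\delta$, so $\delta_{l+1}(z')\le2\lambda^{20}\delta$. The claim is therefore clear if $\pi(F)$ misses $[\pi(z)+\delta/2,\pi(z)+\delta]$. Otherwise, by \eqref{eq:bilip}, one of the components of $\Phi$ in the original coordinates, say $\Phi_i$, has $|\Phi_i(v)|\gtrsim\lambda^7\delta$.

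The cells $Q_l(z')$ for which $v_{l+1}(z')$ meets $v$ have heights within $5\delta$ of $u(z)$. By regularity, their numbers $\delta_l$ have sum at most $10\lambda^{-2}\delta$. The set $\Phi_i(v_{l+1}(z'))$ lies in a bounded dilate of the $i$-th projection of the cube defining $Q_{l+1}(z')$. Thus (b) gives
\[
 |\Phi_i(v\cap V_{l+1})|\lesssim\kappa^{50}\lambda^{-2}\delta=\lambda^{23}\delta.
\]
Since $\Phi_i$ is $1$-Lipschitz, $|v\setminus V_{l+1}|\gtrsim\lambda^7\delta$. This proves \eqref{eq:gaps}.\qed

\section{Proof of the spherical maximal theorem}\label{sec:spherical}

The necessity of \eqref{eq:Cpq} and \eqref{eq:Clog} is contained in \cite{SWW97}. We prove sufficiency, first for sums of atoms and radii in $[1,2]$. All bounds are uniform, so we may assume that $E$ is finite.

\subsection{An estimate for sums of atoms}
An \emph{atom} on a dyadic cube $Q\subset\R^d$ is a Borel function $b_Q$ with $|b_Q|\le\one_Q$ which is orthogonal to the polynomials of degree less than $d$. Let $E\subset[1,2]$ and $0<\gamma<1$. Let $\omega$ be a positive function of the dyadic numbers $\delta\le1$, and let $\Delta=\{\delta_1>\delta_2>\cdots\}$ be a set of such numbers, with
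\begin{equation}\label{eq:gauge}
\begin{gathered}
 \delta N(E,\delta)\le\omega(\delta),\qquad2^{\gamma-1}\omega(\delta)\le\omega(\delta/2)\le\omega(\delta),\\
 \omega(\delta_{i+l})\le\gamma^{-1}2^{-\gamma l}\omega(\delta_i).
\end{gathered}
\end{equation}
If $d=2$, we assume that $\Delta$ contains all dyadic numbers $\delta\le1$. Write $\omega_Q=\omega(\ell(Q))$, and set
\[
 K_2=6K_1+8,\qquad p_0=K_2/(K_2-1).
\]

\begin{proposition}\label{prop:atoms}
For $1\le r<p_0$ and finite sums over distinct cubes with $\ell(Q)\in\Delta$,
\[
 \Big\|\M_E\sum_Qa_Q\ell(Q)^{1-d}b_Q\Big\|_r^r\lesssim_{d,\gamma,r}\sum_Q|a_Q|^r\omega_Q.
\]
\end{proposition}

\begin{proof}
Fix a measurable function $t:\R^d\to E$, and put $e_Q(x)=\ell(Q)^{1-d}A_{t(x)}b_Q(x)$. Let $X_Q$ be the set of $x$ for which the sphere with center $x$ and radius $t(x)$ meets the interior of $Q$. Then $|e_Q|\lesssim\one_{X_Q}$ and $|X_{3Q}|\lesssim\omega_Q$. This proves the case $r=1$. It also shows that the map $\psi\mapsto\{\omega_Q^{-1}\int\psi e_Q\}_Q$ is bounded from $L^\infty$ to $\ell^\infty$.

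By duality and the Marcinkiewicz theorem, it suffices to prove that this map is of restricted weak type $(K_2,K_2)$ for the weights $\omega_Q$. Thus, for a set $U$ of finite measure and small $\kappa$, we must show that
\begin{equation}\label{eq:rwt}
 \sum_{Q\in\cP}\omega_Q\lesssim\kappa^{-K_2}|U|,\qquad\cP=\Big\{Q:\Big|\int_Ue_Q\Big|>\kappa\omega_Q\Big\}.
\end{equation}

\emph{A single scale.}
Let $f=\sum_{j\ge0}f_j$ be a Littlewood--Paley decomposition. The standard $L^2$ estimate \cite{SWW95}, \cite[Lemma~2.2]{STW} is
\[
 \|\M_Ef_j\|_2^2\lesssim N(E,2^{-j})2^{-j(d-1)}\|f_j\|_2^2.
\]
If $f=\sum a_Qb_Q$ with all sides equal to $\delta$, the vanishing moments give $\|f_j\|_2^2\lesssim\min\{1,(2^j\delta)^{2d}\}\delta^d\sum|a_Q|^2$. Summing in $j$ by \eqref{eq:gauge}, we obtain $\|\sum a_Qe_Q\|_2^2\lesssim\omega(\delta)\sum|a_Q|^2$. By duality, the cubes of $\cP$ of side $\delta$ contribute $O(\kappa^{-2}|U|)$ to \eqref{eq:rwt}. Replacing $U$ by $U\cap X_{3B}$, we also get
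\begin{equation}\label{eq:KT}
 \sum_{Q\in\cP,\ Q\subset3B,\ \ell(Q)=\delta}\omega_Q\lesssim\kappa^{-2}\omega_B
\end{equation}
for dyadic cubes $B$ of side at most $1$. We may therefore discard a bounded number of scales. By bounded overlap, we may then assume that all cubes of $\cP$ lie in one dyadic cube $B_*$ of diameter at most $1/2$.

\emph{A second moment estimate.}
For dyadic $B\subset B_*$ let $W(B)=\sum_{Q\in\cP,\,Q\subset B}\omega_Q$. Let $\Gamma$ be the maximum of $W(B)/\omega_B$, attained at $B_0$. If $\ell(Q')\le\ell(Q)$, polar coordinates about the center of $Q'$ give
\[
 |X_Q\cap X_{Q'}|\lesssim\frac{\ell(Q)}{\ell(Q)+\dist(Q,Q')}\,\omega_{Q'}.
\]
Hence, by \eqref{eq:gauge}, for every $\cP'\subset\cP$,
\begin{equation}\label{eq:second}
 \int\Big(\sum_{\cP'}\one_{X_Q}\Big)^2\lesssim\sum_{Q\in\cP'}\omega_Q\sum_{s\ge0}2^{-\gamma s}\sum_B\frac{W(B)}{\omega_B}\lesssim\Gamma\sum_{\cP'}\omega_Q.
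\end{equation}
Here $B$ runs over the dyadic cubes of side $2^s\ell(Q)$ with $Q\subset3B$ which lie in the smallest dyadic cube containing $\bigcup\cP'$. Since $|U\cap X_Q|\gtrsim\kappa\omega_Q$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{eq:Hall}
 \Big|U\cap\bigcup_{\cP'}X_Q\Big|\ge c\kappa^2\Gamma^{-1}\sum_{\cP'}\omega_Q.
\end{equation}
It therefore suffices to prove that $\Gamma\lesssim\kappa^{2-K_2}$.

\emph{Heavy cubes.}
Call $B\subset B_0$ heavy if $W(B)\ge\kappa^3\Gamma\omega_B$. Apply \eqref{eq:second} to the cubes of $\cP$ in $B_0$. The integrand is supported in $X_{B_0}$, so the left-hand side is
\[
 \gtrsim\kappa^2W(B_0)^2/\omega_{B_0}=\kappa^2\Gamma W(B_0).
\]
The terms in which $B$ is not heavy, or $2^{-\gamma s}\le\kappa^3$, contribute $O(\kappa^3\Gamma W(B_0))$. In the other terms we sum over $Q$ by \eqref{eq:KT}. We find $s\lesssim\log(1/\kappa)$ such that the heavy cubes with side in $2^s\Delta$ satisfy $\sum W(B)\gtrsim\kappa^4\Gamma W(B_0)$.

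Restrict the index $i$ of the sides $2^s\delta_i$ to a suitable residue class modulo $\lceil C\log(1/\kappa)\rceil$. We obtain a set $\Delta'$ of sides such that the family $\mathcal B$ of heavy cubes with side in $\Delta'$ satisfies
\begin{equation}\label{eq:heavy}
 \sum_{B\in\mathcal B}W(B)\ge\kappa^5\Gamma W(B_0).
\end{equation}
By \eqref{eq:gauge}, if $C$ is large, both $\omega(\delta)$ and $\delta/\omega(\delta)$ decrease by a factor at least $\kappa^{-1000}$ from each element of $\Delta'$ to the next smaller one.

\emph{Application of Theorem~\ref{thm:packing}.}
By \eqref{eq:Hall} and the marriage theorem for measurable sets \cite{BV}, there are disjoint sets $U_Q\subset X_Q$ with $|U_Q|=c\kappa^2\omega_Q/\Gamma$, for $Q\in\cP$ with $Q\subset B_0$. Let $U'$ be their union. For $x\in U_Q$ choose $y(x)\in Q$ measurably, with $|x-y(x)|=t(x)$. Let $\mu$ be the image of Lebesgue measure on $U'$ under $(y,t)$. For $B\in\mathcal B$,
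\[
 \mu(B\times\R)\ge c\kappa^2W(B)/\Gamma\ge c\kappa^5\omega_B,
\]
and $\sum_{\mathcal B}\mu(B\times\R)\ge\kappa^5\Gamma|U'|$ by \eqref{eq:heavy}.

Let $\cS$ consist of the dyadic cubes $B\times I$, with $B\in\mathcal B$ of side $\delta$, that satisfy two conditions. First, $\mu(B\times I)\ge\kappa^6\delta$. Second, the proper dyadic subintervals of $I$ which meet $E$ and have length in $\Delta'$ have total length at most $\kappa^{300}\delta$.

For fixed $B$, the cubes violating the first condition have mass $O(\kappa^6\omega_B)$. Summed over $I$, the lengths in the second condition are $O(\kappa^{1000}\omega_B)$. Since $\mu(B\times I)\lesssim\delta$, the cubes violating it have mass $O(\kappa^{700}\omega_B)$. Thus
\[
 \sum_{\cS}\mu(B\times I)\ge\tfrac12\kappa^5\Gamma|U'|.
\]

A cube $B$ of side $\delta$ contains at most $\kappa^{-3}\omega(\delta)/\omega(\delta')$ heavy cubes of side $\delta'$. Hence the cubes of $\mathcal B$ strictly contained in $B\in\mathcal B$ have sides of total length $O(\kappa^{997}\delta)$. So $\cS$ satisfies the hypotheses of Theorem~\ref{thm:packing} with $\kappa^6$ in place of $\kappa$. We conclude that $\Gamma\le2\kappa^{-6K_1-5}$, as required.
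\end{proof}

\subsection{Atomic decomposition}
Let $1<p<p_0$ and $f\in C_c(\R^d)$. For $n\in\Z$, consider the maximal dyadic cubes on which $|f|$ has mean greater than $2^n$. On each of them replace $f$ by its orthogonal projection onto the polynomials of degree less than $d$, and call the result $f^{(n)}$. Then $|f^{(n)}|\lesssim2^n$, and $f^{(n)}=f$ for large $n$. The difference $f^{(n+1)}-f^{(n)}$ is $C2^n$ times a sum of atoms on these cubes. Collecting the terms with the same cube, we obtain
\[
 f=\sum_Qc_Qb_Q,\qquad c_Q\ge0,\qquad\sum_Qc_Q\one_Q\lesssim Mf.
\]
In particular $\sum c_Q^p|Q|\lesssim\|f\|_p^p$.

If $t\in E^k$ and $\ell(Q)>2^k$, then $|A_tb_Q|\le\one_{3Q}$. By duality and the maximal theorem, $\|\sum c_Q\one_{3Q}\|_p\lesssim\|f\|_p$. So it remains to estimate
\[
 F=\sup_k\M_{E^k}\Big(\sum_{\ell(Q)\le2^k}c_Qb_Q\Big).
\]
By Fatou's lemma we may assume that the sums are finite.

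Put $\beta=(d-1)(p-1)$. For nonempty $E^k$ we apply Proposition~\ref{prop:atoms} to $2^{-k}E^k$ with
\[
 \omega(2^{-n})=2^{-n(1-\beta)}L_n^{1-p}\nu_{k,n},
\]
where $L_n$ and $\nu_{k,n}$ are defined below. If $E^k$ is empty, we set $\nu_{k,n}=0$.

In case (i) we have $0<\beta<1$. Let $\gamma=\frac12\min\{\beta,1-\beta\}$, $L_n=1$, and
\[
 \nu_{k,n}=\sum_{n'\ge0}2^{-\gamma|n-n'|}2^{-n'\beta}N_{k,n'}.
\]
Then \eqref{eq:gauge} holds with $\Delta$ the set of all dyadic numbers $\delta\le1$. By \eqref{eq:Cpq} and Minkowski's inequality,
\begin{equation}\label{eq:nu}
 \sup_j\big\|\{\nu_{j+n,n}\}_{n\ge0}\big\|_{\ell^{q/p}}\lesssim1.
\end{equation}

In case (ii) we have $\beta=1$ and $d\ge3$. Let $L_n=n+2$, and let $\nu_{k,n}$ be the supremum in \eqref{eq:Clog}. Then \eqref{eq:nu} holds for $q=\infty$, and for $q=p$ if $E\subset[1,2]$. Choose one $n$ uniformly at random from each range $2^l\le n+2<2^{l+1}$, and let $\Delta$ consist of the resulting numbers $2^{-n}$. Then \eqref{eq:gauge} holds with $\gamma$ depending only on $d$. A sum over all cubes is the expectation of the sum over the cubes with side in $\Delta$, with the coefficients multiplied by $2^l$. By Jensen's inequality, Proposition~\ref{prop:atoms} therefore holds for sums over all sides, with $\omega(2^{-n})$ replaced by $L_n^{r-1}\omega(2^{-n})$.

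In both cases, rescaling gives, for $1\le r<p_0$ and any collection of the cubes with $\ell(Q)\le2^k$,
\begin{equation}\label{eq:rescaled}
 \Big\|\M_{E^k}\sum_Qc_Qb_Q\Big\|_r^r\lesssim\sum_Qc_Q^p|Q|\,\nu_{k,n}\,h_{Q,n}^{r-p}.
\end{equation}
Here $\ell(Q)=2^{k-n}$ and $h_{Q,n}=c_QL_n2^{-n(d-1)}$.

\subsection{Summation over the radii}
Fix $r\in(p,p_0)$ and $s>0$. For each $k$, apply \eqref{eq:rescaled} with exponent $1$ to the cubes with $h_{Q,n}>s$, and with exponent $r$ to the others. Write $\ell(Q)=2^{j(Q)}$. By Chebyshev's inequality,
\[
 s^p|\{F>s\}|\lesssim\sum_Qc_Q^p|Q|\sum_{n\ge0}\nu_{j(Q)+n,n}\min\Big\{\Big(\frac s{h_{Q,n}}\Big)^{p-1},\Big(\frac{h_{Q,n}}s\Big)^{r-p}\Big\}.
\]
We take the $\ell^{q/p}$ norm over dyadic $s$. Since $h_{Q,n+1}\le\frac34h_{Q,n}$, the minimum has bounded sums both over $n$ and over dyadic $s$. Minkowski's inequality, Schur's test, and \eqref{eq:nu} give
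\[
 \|F\|_{L^{p,q}}^p\lesssim\sum_Qc_Q^p|Q|\lesssim\|f\|_p^p.
\]
This proves Theorem~\ref{thm:main}.\qed

\end{document}
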